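\documentclass[reqno]{amsart}
\usepackage{mathtools,amssymb,mathrsfs}
\usepackage[hmargin=1.3in,vmargin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\DD}{\mathbb{D}^{1,2}_{*}(\mu)}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\wick}[1]{\,{:}#1{:}\,}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Absence of first integrals for nonlinear wave equations]{Gibbs measures and the absence of first integrals for two-dimensional nonlinear wave equations}
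\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study conserved quantities of defocusing Wick-ordered nonlinear wave equations on $\T^2$ at thermal equilibrium. First, for the cubic equation, we show that a first integral is constant as soon as its Hamiltonian vector field is square integrable with respect to the Gibbs measure, with values in the symplectic space $H^{1/2}\times H^{-1/2}$. Secondly, we show that the Gibbs measure is the only stationary solution of the Liouville equation with a density in the corresponding Gross--Sobolev space. For higher odd powers, the same results hold with a logarithmic weight. They follow from an almost sure property of the dynamics: the equation linearized at a Gibbs-typical solution has no bound states, and in particular no nonzero almost periodic solutions. The proof uses resonances between pairs of thermally excited high frequencies, a Gaussian contraction identity, and a random matrix estimate in which logarithmic factors are tracked exactly.
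\end{abstract}

\maketitle

\section{Introduction}

Invariant Gibbs measures are now available for many Hamiltonian PDEs on compact domains; see \cite{Fri,LRS,MV,Bou96,OT}. Much less is known about the measure-preserving flows obtained in this way. The question of their ergodicity goes back to the first works on the subject \cite{LRS,MV}, and it is open for the standard non-integrable wave and Schr\"odinger equations. It asks whether every measurable conserved quantity is constant. In classical mechanics, it is preceded by Poincar\'e's problem, which asks the same for differentiable conserved quantities. To our knowledge, that problem was also open for these flows.

\medskip
In this paper, we solve Poincar\'e's problem for the defocusing nonlinear wave equations on $\T^2$ at thermal equilibrium. For the cubic equation, we do so at the lowest Sobolev regularity at which the Poisson bracket is continuous. We begin with an informal description of the two objects involved.

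\subsection{Gibbs measures}

Let $r\in\N=\{1,2,\ldots\}$ and $p=2r+1$. We consider
\begin{equation}\label{NLW}
\partial_t^2u+(1-\Delta)u+\wick{u^p}=0\,,\qquad u:\R\times\T^2\to\R\,,
\end{equation}
where the colons denote Wick ordering. With $v=\partial_tu$, the Hamiltonian and the Gibbs measure are formally
\[
H(u,v)=\int_{\T^2}\Bigl(\frac{v^2+u^2+|\nabla u|^2}{2}+\frac{\wick{u^{p+1}}}{p+1}\Bigr)dx\,,\qquad d\mu=\frac1Z\,\ee^{-H}\,du\,dv\,.
\]
Thus $\mu$ is the product of a $P(\varphi)_2$ measure \cite{Sim} and of white noise. Oh and Thomann \cite{OT} constructed a global flow of \eqref{NLW} which preserves $\mu$, using Bourgain's invariant measure argument \cite{Bou96}. Typical solutions are distributions, for which neither the energy nor the momentum is defined.

Ergodicity is known when damping and noise are added to \eqref{NLW}; see \cite{Tol}, and \cite{BDL} for rates of convergence. In infinite volume, mixing was recently proved for the integrable KdV equation with white noise data \cite{ZL}. For \eqref{NLW} there is no external noise, and waves cannot escape to spatial infinity.

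\subsection{First integrals}

Poincar\'e \cite{Poi} showed that a generic perturbation of a non-degenerate integrable system has no first integral which is analytic, also in the perturbation parameter, and independent of the energy. The reason is that resonances are dense. Fermi \cite{Fer} related this result to the ergodic hypothesis. For wave systems on $\R^d$, Zakharov and Schulman \cite{ZS} developed the same idea at the level of formal expansions around the zero solution. The Coleman--Mandula theorem \cite{CM} is a counterpart in scattering theory. These arguments concern a neighbourhood of the vacuum, and they use the continuity of the wave vector. They do not apply to solutions of infinite energy on a torus.

In the opposite direction, KAM theory gives first integrals on Cantor sets of positive measure in finite dimensions \cite{Pos}. It also gives quasi-periodic solutions of wave equations on $\T^d$; see for instance \cite{BB}. The latter are regular, and so they form a null set for $\mu$.

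The closest result concerning $\mu$ itself is that of Ammari and Sohinger \cite{AS}. They show that a state which has a density in a Gross--Sobolev space and satisfies the Kubo--Martin--Schwinger (KMS) condition is the Gibbs measure. The KMS condition is much stronger than stationarity. Indeed, their characterization also holds for the linear equation, which has many stationary states with smooth densities. A characterization by stationarity alone has to make use of the nonlinearity.

\medskip
Our results are Theorems \ref{thm:bound} and \ref{thm:integrals} and their corollaries. Theorem \ref{thm:bound} shows that the linearized equation almost surely has no bound states. Theorem \ref{thm:integrals} shows that first integrals are constant. Corollary \ref{cor:Liouville} characterizes $\mu$ among the stationary states.

\section{Setting and results}

\subsection{General setting}

\subsection*{Notation}
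We equip $\T^2=(\R/2\pi\Z)^2$ with the normalized Lebesgue measure. For $n\in\Z^2$, we write $\widehat f(n)=\int f(x)\ee^{-\ii n\cdot x}dx$ and $\jb n=(1+|n|^2)^{1/2}$. For functions of time, we write $\widehat\varphi(\omega)=\int\varphi(t)\ee^{\ii\omega t}dt$. The dyadic blocks of $\Z^2$ are
\[
D_0=\{|n|<2\}\,,\qquad D_\ell=\{2^\ell\le|n|<2^{\ell+1}\}\quad(\ell\ge1)\,.
\]
The constants implied by $\lesssim$ may depend on $r$, and on a frequency or a test function which has been fixed. They never depend on dyadic scales.

\subsection*{Linear Hamiltonian structure}
Let $\HH^s=H^s\times H^{s-1}$, with real-valued components. We write $\Psi=(\psi,\chi)$ for its elements. The symplectic form
\[
\sigma(\Psi,\Psi')=\int_{\T^2}(\psi\chi'-\chi\psi')\,dx
\]
is continuous on $\HH^s$ if and only if $s\ge1/2$. The space $\HH:=\HH^{1/2}$ is the symplectic Hilbert space of the wave equation \cite{Kuk}. The group $S(t)$ of the linear equation $\partial_t^2u+(1-\Delta)u=0$ is isometric on each $\HH^s$, and it preserves $\sigma$. We set
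\begin{equation}\label{star_norm}
\varepsilon_\ell(\Psi)^2=\sum_{n\in D_\ell}\bigl(\jb n|\widehat\psi(n)|^2+\jb n^{-1}|\widehat\chi(n)|^2\bigr)\,,\qquad
\|\Psi\|_*^2=\sum_{\ell\ge0}(\ell+1)^{r-1}\varepsilon_\ell(\Psi)^2\,,
\end{equation}
and we denote by $\HH_*$ the space defined by this norm. \emph{For the cubic equation, $\HH_*=\HH$.} For every $r$ and every $s>1/2$, we have $\HH^s\subset\HH_*\subset\HH$.

\subsection*{The Gibbs measure and the flow}
Fix $\epsilon>0$ sufficiently small depending on $r$. For $z=(u,v)\in\HH^{-\epsilon}$, let
\begin{equation}\label{a_n}
a_n=\frac{\jb n\widehat u(n)+\ii\widehat v(n)}{\sqrt2}\,,\qquad\text{so that}\qquad\widehat u(n)=\frac{a_n+\overline{a_{-n}}}{\sqrt2\,\jb n}\,.
\end{equation}
Let $\mu_0$ be the Gaussian measure under which the $a_n$, $n\in\Z^2$, are independent standard complex Gaussians. We write $\E_0$ for the corresponding expectation. We denote by $U_j=U_j(z)$ a Borel version of $\wick{u^j}$, with $U_0=1$. It is the limit of the Wick powers of the mollified field in $L^q(\mu_0;W^{-\kappa,\infty})$, for all $q<\infty$ and $\kappa>0$. The Gibbs measure is
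\[
d\mu=\frac1Z\exp\Bigl(-\frac1{p+1}\int_{\T^2}U_{p+1}\,dx\Bigr)\,d\mu_0\,.
\]
By Nelson's estimate, its density belongs to $L^q(\mu_0)$ for all $q<\infty$; see \cite{Sim,OT}. We write $\E$ for the expectation under $\mu$.

We use the following known result. Part (ii) is due to Oh and Thomann \cite{OT}. Part (i) is the usual local theory based on Sobolev embeddings; see \cite{GKOT}.

\begin{proposition}\label{prop:flow}
For $\mu$-almost every $z$, the equation
\begin{equation}\label{w_eq}
\partial_t^2w+(1-\Delta)w+\sum_{j=0}^p\binom pjU_j(S(t)z)\,w^{p-j}=0
\end{equation}
has the following properties.
\begin{itemize}
\item[(i)] Its nonlinearity is a continuous polynomial map from $H^{1-\epsilon}$ to $H^{-\epsilon}$, with coefficients which are locally integrable in time. Hence solutions with $(w,\partial_tw)$ continuous in $\HH^{1-\epsilon}$ are unique. The data whose solution exists up to a given time form an open set, on which the solution is a $C^1$ function of the data.
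\item[(ii)] The solution with zero data is global.
\end{itemize}
With $w$ as in \textup{(ii)}, the maps $\Phi_tz=S(t)z+(w(t),\partial_tw(t))$ form a measurable flow which preserves $\mu$.
\end{proposition}

Suppose that $z,z'$ are random variables whose laws are absolutely continuous with respect to $\mu_0$, and that $z'-z\in\HH^{1-\epsilon}$ has first component $w$. Passing to the limit in the binomial formula for Hermite polynomials, we get
\begin{equation}\label{binomial}
U_j(z')=\sum_{l=0}^j\binom jlU_l(z)\,w^{j-l}\qquad\text{almost surely, for }j\le p+1\,.
\end{equation}
In particular, the nonlinearity in \eqref{w_eq} equals $U_p(\Phi_tz)$ for almost every $(z,t)$.

\subsection*{The linearized equation}
The linearization of \eqref{NLW} along the orbit of $z$ is
\begin{equation}\label{lin}
\partial_t^2\psi+(1-\Delta)\psi+p\,U_{2r}(\Phi_tz)\,\psi=0\,,\qquad\Psi=(\psi,\partial_t\psi)\,.
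\end{equation}
By duality, the fractional Leibniz rule and the embedding $H^{1/2}\subset L^4$, we have
\begin{equation}\label{product}
\|U\psi\|_{H^{-1/2}}\lesssim\|U\|_{W^{-1/2,4}}\|\psi\|_{H^{1/2}}\,.
\end{equation}
Since $\mu$ is invariant, $\|U_{2r}(\Phi_tz)\|_{W^{-1/2,4}}$ is almost surely locally integrable in $t$. Hence Duhamel's formula defines a bounded invertible propagator $\Lambda_t(z)$ of \eqref{lin} on $\HH$. It preserves $\sigma$ because the potential is real. In the same way, $\Lambda_t(z)$ is bounded on $\HH^s$ for $1/2<s<1$.

\subsection*{The Gross--Sobolev space}
A \emph{cylindrical function} is a smooth function of finitely many Fourier coefficients of $z$ which is bounded together with its derivatives. Its Hamiltonian vector field $X_F=(\delta F/\delta v,-\delta F/\delta u)$ is characterized by $DF(z)h=\sigma(X_F(z),h)$.

\begin{definition}\label{def:space}
We write $F\in\DD$ if there are cylindrical functions $F_i$ such that $F_i\to F$ in $L^2(\mu)$ and $X_{F_i}$ converges in $L^2(\mu;\HH_*)$. We denote the latter limit by $X_F$. We call $F$ a \emph{first integral} if, for every $t\in\R$, we have $F\circ\Phi_t=F$ almost surely.
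\end{definition}

The field $X_F$ does not depend on the approximating sequence; see Lemma \ref{lem:lines}.

\subsection{Main results}

Our first result concerns all solutions of the linearized equation at once. It says that a solution which is bounded on average converges weakly to zero on average. This is the dynamical form of the absence of bound states which is familiar from the RAGE theorem.

\begin{theorem}[The linearized equation has no bound states]\label{thm:bound}
The following holds for $\mu$-almost every $z$. If $\Psi\in C([0,\infty);\HH)$ solves \eqref{lin} and
\begin{equation}\label{mean_bounded}
\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau\|\Psi(t)\|_*^2\,dt<\infty\,,
\end{equation}
then for every $m\in\Z^2$
\[
\lim_{\tau\to\infty}\frac1\tau\int_0^\tau\bigl(|\widehat\psi(t,m)|+|\partial_t\widehat\psi(t,m)|\bigr)\,dt=0\,.
\]
\end{theorem}

\begin{corollary}[Almost periodic and bounded perturbations]\label{cor:ap}
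The following holds for $\mu$-almost every $z$.
\begin{itemize}
\item[(i)] Equation \eqref{lin} has no nonzero solution which is almost periodic with values in $\HH_*$.
\item[(ii)] Let $1/2<s<1$. The solutions of \eqref{lin} which are bounded in $\HH^s$ for $t\ge0$ form an isotropic space for $\sigma$. In particular, for each smooth $g\neq0$, at least one of the solutions with data $(g,0)$ and $(0,g)$ is unbounded in $\HH^s$.
\end{itemize}
\end{corollary}

By (i), the invariant tori of any dimension along which \eqref{lin} has a nonzero almost periodic Floquet solution in $\HH_*$ together form a null set for $\mu$. We now state the answer to Poincar\'e's problem.

\begin{theorem}[First integrals are constant]\label{thm:integrals}
Every first integral $F\in\DD$ of \eqref{NLW} is $\mu$-almost surely constant.
\end{theorem}

Let $X(z)=(v,(\Delta-1)u-U_p(z))$ be the vector field of \eqref{NLW}.

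\begin{corollary}[Regular stationary states are Gibbs]\label{cor:Liouville}
Let $\rho\in\DD$ be a probability density with respect to $\mu$. Suppose that $\rho\,d\mu$ is a stationary solution of the Liouville equation, that is,
\[
\int DG(z)X(z)\,\rho(z)\,d\mu(z)=0
\]
for all cylindrical functions $G$. Then $\rho=1$.
\end{corollary}

\begin{remark}
We comment on the scope of these results.
\begin{itemize}
\item[(i)] All of them are false for the linear equation, which conserves each $|a_n|^2$.
\item[(ii)] The first integrals in Theorem \ref{thm:integrals} need not be local, analytic or continuous. The space $\DD$ contains, for example, all bounded $C^1$ functions on $\HH^{-\epsilon}$ with bounded derivative.
\item[(iii)] We do not prove ergodicity. We also do not treat the larger Malliavin class, which corresponds to $X_F\in L^2(\mu;\HH^0)$. Thus, compared with \cite{AS}, Corollary \ref{cor:Liouville} removes the KMS condition but asks for more regularity of the density.
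\end{itemize}
\end{remark}

\subsection{Strategy of proofs}

The Hamiltonian vector field of a first integral solves \eqref{lin}. Hence Theorem \ref{thm:integrals} reduces to Theorem \ref{thm:bound}. As in Poincar\'e's argument, the latter rests on a dense set of resonances. Here they are supplied by the high frequencies, all of which are excited at equilibrium.

Let $b_n$ be the complex amplitudes of $\Psi$, and fix $k\neq0$. The product $\overline{a_n}b_{n+k}$ is a forced oscillator with frequency $\jb{n+k}-\jb n$. In two dimensions, these frequencies become dense in $[-|k|,|k|]$. This is the resonance condition familiar from Landau damping. A Gaussian contraction shows that all these oscillators have a common forcing term, namely the $k$-th Fourier coefficient of $U_{2r-1}\psi$. Under \eqref{mean_bounded}, we deduce that this coefficient has no time frequencies in $(-|k|,|k|)$. Further contractions remove the factors of $u$ one by one, until only $\psi$ remains.

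There are two difficulties. The first is that $\Psi$ may depend on the whole trajectory, about which little is known. We therefore use probabilistic estimates at a single time only, in the form of operator norm bounds which hold for all $\Psi$ simultaneously. The second is that $\HH_*$ is critical for the argument. The frequencies of size $2^L$ give a small error only on average over $L$, and we conclude by the divergence of $\sum1/L$.

\subsection{Structure of the paper}
In Section \ref{sec:pairs}, we derive the equation for the resonant pairs and state the two probabilistic estimates that we need. Section \ref{sec:bound} contains the proofs of Theorem \ref{thm:bound} and Corollary \ref{cor:ap}. Section \ref{sec:integrals} contains the proofs of Theorem \ref{thm:integrals} and Corollary \ref{cor:Liouville}. Appendix \ref{app:chaos} collects facts on Wiener chaos, and Appendix \ref{app:estimates} proves the two probabilistic estimates.

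\section{Resonant pairs of high frequencies}\label{sec:pairs}

\subsection{The contraction identity}

Given $z$ and $\Psi=(\psi,\chi)\in\HH$, we write
\[
b_n=\frac{\jb n\widehat\psi(n)+\ii\widehat\chi(n)}{\sqrt2}\,,\qquad
y^{(j)}_k=\widehat{U_j\psi}(k)=\sum_m\widehat U_j(k-m)\,\widehat\psi(m)\,.
\]
The series converges absolutely since $U_j\in H^{-1/2}$. Note that $y^{(0)}_k=\widehat\psi(k)$ and $y^{(j)}_{-k}=\overline{y^{(j)}_k}$. In these variables, \eqref{NLW} and \eqref{lin} read
\begin{equation}\label{ab_eq}
\dot a_n=-\ii\jb na_n-\frac{\ii}{\sqrt2}\,\widehat U_p(n)\,,\qquad
\dot b_n=-\ii\jb nb_n-\frac{\ii p}{\sqrt2}\,y^{(2r)}_n\,.
\end{equation}

By \eqref{a_n}, we have $\E_0[\overline{a_n}\,u(x)]=\ee^{\ii n\cdot x}/(\sqrt2\jb n)$. Wick's theorem then gives, for $j\ge1$,
\begin{equation}\label{wick}
\overline{a_n}\,\widehat U_j(q)=\wick{\overline{a_n}\,\widehat U_j(q)}+\frac{j}{\sqrt2\,\jb n}\,\widehat U_{j-1}(q-n)\,.
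\end{equation}
We take \eqref{wick} as the pointwise definition of the Wick product on its right-hand side. It follows that, for all $\psi\in H^{1/2}$,
\begin{equation}\label{contraction}
\jb n\,\overline{a_n}\,y^{(j)}_{n+k}=\frac j{\sqrt2}\,y^{(j-1)}_k+\jb n\sum_m\wick{\overline{a_n}\,\widehat U_j(n+k-m)}\widehat\psi(m)\,.
\end{equation}
Set $\Omega_n=\jb{n+k}-\jb n$. Combining \eqref{ab_eq} with \eqref{contraction} for $j=2r$, we find that along solutions
\begin{multline}\label{pair_eq}
(\partial_t+\ii\Omega_n)\bigl(\jb n\,\overline{a_n}\,b_{n+k}\bigr)=-\ii rp\,y^{(2r-1)}_k+\frac{\ii}{\sqrt2}\,\jb n\,\overline{\widehat U_p(n)}\,b_{n+k}\\
-\frac{\ii p}{\sqrt2}\,\jb n\sum_m\wick{\overline{a_n}\,\widehat U_{2r}(n+k-m)}\widehat\psi(m)\,.
\end{multline}
The first term on the right-hand side does not depend on $n$. We make the other two small by averaging over $n$.

\subsection{Averaging over resonant sets}

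Fix $k\in\Z^2\setminus\{0\}$. For a large integer $L$, let
\[
N=2^L\,,\qquad T=N/L^r\,.
\]
We divide $[-|k|,|k|]$ into intervals $I_i$ of equal length, this length being between $1/(2T)$ and $1/T$.

\begin{lemma}\label{lem:sectors}
There is $L_0=L_0(k)\geq 4$ such that, for $L\ge L_0$, we have $|k|\le N/4$ and there are disjoint sets $\Gamma_i\subset D_L$ with the following properties. They have the same cardinality $J$, which is comparable to $NL^r=N^2/T$, and $\Omega_n\in I_i$ for $n\in\Gamma_i$.
\end{lemma}

\begin{proof}
For $n\in D_L$, we have $\Omega_n=k\cdot n/|n|+O(1/N)$, and $1/N=o(1/T)$. Choose a unit vector $\theta_i$ such that $k\cdot\theta_i$ is the midpoint of $I_i$. If $L$ is large and the angle between $n\in D_L$ and $\theta_i$ is at most $1/(8|k|T)$, then $\Omega_n$ lies in the interior of $I_i$. This annular sector contains a rectangle with sides $\gtrsim N$ and $\gtrsim N/T=L^r$. Both sides are large, so the rectangle contains $\gtrsim NL^r$ lattice points.
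\end{proof}

We define
\begin{equation}\label{M_def}
M_{im}=\frac1J\sum_{n\in\Gamma_i}\jb n\wick{\overline{a_n}\,\widehat U_{2r}(n+k-m)}
\end{equation}
and
\begin{equation}\label{R_def}
R_i(z,\Psi)=\frac1J\sum_{n\in\Gamma_i}\jb n\Bigl(\frac{|a_n|}T+|\widehat U_p(n)|\Bigr)|b_{n+k}|+\Bigl|\sum_mM_{im}\widehat\psi(m)\Bigr|\,.
\end{equation}
Let $B_i=J^{-1}\sum_{n\in\Gamma_i}\jb n\overline{a_n}b_{n+k}$. We average \eqref{pair_eq} over $\Gamma_i$ and use that $|\Omega_n-\omega|\le1/T$ for $\omega\in I_i$. This gives, for almost every $t$ and all $\omega\in I_i$,
\begin{equation}\label{B_eq}
\bigl|(\partial_t+\ii\omega)B_i+\ii rp\,y^{(2r-1)}_k\bigr|+\frac{|B_i|}T\lesssim R_i\,.
\end{equation}

We measure the errors $R_i$ by means of
\begin{equation}\label{delta_def}
\delta_L(\Psi)^2=\sum_{\ell\ge0}\alpha_{L,\ell}\,\varepsilon_\ell(\Psi)^2\,,\qquad
\alpha_{L,\ell}=L^r\,2^{-|\ell-L|/4}+\Bigl(\frac{\ell+1}L\Bigr)^{1/2}\one_{\ell<L}\,.
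\end{equation}
Since $\sum_{L\ge1}\alpha_{L,\ell}/L\lesssim(\ell+1)^{r-1}$, we obtain from \eqref{star_norm} that
\begin{equation}\label{delta_sum}
\sum_{L\ge1}\frac{\delta_L(\Psi)^2}L\lesssim\|\Psi\|_*^2\,.
\end{equation}

\begin{proposition}[Uniform bound on the errors]\label{prop:errors}
For $k\neq0$ and $L\ge L_0(k)$, there are random variables $Q_{k,L}\geq 0$ with $\sup_L\E Q_{k,L}^2<\infty$ such that, for almost every $z$ and all $\Psi\in\HH$,
\[
\Bigl(\sum_iR_i(z,\Psi)^2\Bigr)^{1/2}\le Q_{k,L}(z)\,\delta_L(\Psi)\,.
\]
\end{proposition}

We also need to average \eqref{contraction} over wide sectors. For $m\in\Z^2$, let
\[
C_{m,L}=\{n\in D_L:\ n\cdot m\ge|n||m|/2\}\,,\qquad
Y^{(j)}_{m,L}=\frac1{|C_{m,L}|}\sum_{n\in C_{m,L}}\jb n\,\overline{a_n}\,y^{(j)}_{n+m}\,.
\]
The cardinality $|C_{m,L}|$ is comparable to $N^2$.

\begin{proposition}[Removing one factor of $u$]\label{prop:wide}
For $1\le j\le2r$, $m\in\Z^2$ and $L\ge1$, there are random variables $P_{j,m,L}\geq 0$ with $\E P_{j,m,L}^2\lesssim2^{-L/2}$ such that, for almost every $z$ and all $\Psi\in\HH$,
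\[
\Bigl|Y^{(j)}_{m,L}-\frac j{\sqrt2}\,y^{(j-1)}_m\Bigr|\le P_{j,m,L}(z)\,\|\Psi\|_{\HH}\,.
\]
\end{proposition}

Propositions \ref{prop:errors} and \ref{prop:wide} do not involve the dynamics. We prove them in Appendix \ref{app:estimates}.

\section{The linearized equation has no bound states. Proof of Theorem \ref{thm:bound}}\label{sec:bound}

\subsection{Time averages}

In this section, functions on $[0,\infty)$ are extended by zero to negative times. For $g\ge0$, let
\[
\MM[g]=\limsup_{\tau\to\infty}\frac1\tau\int_0^\tau g(t)\,dt\,.
\]
The functional $\MM$ is subadditive and satisfies H\"older's inequality. If $\MM[g]<\infty$, and $\kappa\ge0$ satisfies $\int(1+|s|)\kappa(s)\,ds<\infty$, then
\begin{equation}\label{mean_conv}
\MM[\kappa*g]\le\|\kappa\|_{L^1}\,\MM[g]\,.
\end{equation}
Indeed, for each $c>\MM[g]$ there is $C$ such that $\int_0^\tau g(t-s)\,dt\le C+c(\tau+|s|)$ for all $\tau\geq 0$ and $s\in\R$.

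By Birkhoff's theorem, every $0\le G\in L^1(\mu)$ satisfies $\E\,\MM[G(\Phi_tz)]=\E G$. We evaluate all random variables at $\Phi_tz$ from now on. We call $z$ \emph{typical} if the following conditions hold.
\begin{itemize}
\item[(a)] The first equation in \eqref{ab_eq} and the inequalities of Propositions \ref{prop:errors} and \ref{prop:wide} hold for almost every $t$.
\item[(b)] For all $j,n$ and all $q<\infty$, both $\MM[\|U_j\|_{W^{-1/4,4}}^q]$ and $\MM[|a_n|^q]$ are finite.
\item[(c)] For all $k\neq0$, with $h_K=\sum_{L=L_0}^K1/L$, we have
\[
\liminf_{K\to\infty}\frac1{h_K}\sum_{L=L_0}^K\frac{\MM[Q_{k,L}^2]}L<\infty\,.
\]
\item[(d)] For all $j,m$, we have $\MM[P_{j,m,L}^2]\to0$ as $L\to\infty$.
\end{itemize}
Almost every $z$ is typical. We obtain (a) from the invariance of $\mu$ and Fubini's theorem, (b) from Birkhoff's theorem, (c) from Fatou's lemma, and (d) from the summability of $2^{-L/2}$.

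Until the end of the proof of Theorem \ref{thm:bound}, we fix a typical $z$ and a solution $\Psi$ which satisfies \eqref{mean_bounded}. By \eqref{product}, (b) and H\"older's inequality,
\begin{equation}\label{three_halves}
\MM\bigl[\|U_j\psi\|_{H^{-1/2}}^{3/2}\bigr]<\infty\,,\qquad\text{and hence}\qquad\MM\bigl[|y^{(j)}_k|^{3/2}\bigr]<\infty\,.
\end{equation}

\begin{definition}
Let $\MM[|y|]<\infty$, and let $O\subset\R$ be open. We say that $y$ has \emph{no spectrum in $O$} if $\MM[|\varphi*y|]=0$ for every $\varphi$ with $\widehat\varphi\in C_c^\infty(O)$.
\end{definition}

If $y$ has no spectrum in $O$, then $\overline y$ has none in $-O$. If $y$ has no spectrum in $O_1$ and none in $O_2$, then it has none in $O_1\cup O_2$, by a partition of unity.

\begin{lemma}\label{lem:derivative}
Let $y$ be locally absolutely continuous on $[0,\infty)$ with $\MM[|y|+|y'|]<\infty$. If $y$ has no spectrum in $\R$, then $y'$ has no spectrum in $\R$, and $\MM[|y|]=0$.
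\end{lemma}

\begin{proof}
The first claim follows from $\varphi*y'=\varphi'*y-y(0)\varphi$. For the second, take $\widehat\varphi\in C_c^\infty(\R)$ with $\int\varphi=1$. For $\lambda>0$, set $\varphi_\lambda(s)=\lambda\varphi(\lambda s)$ and $\kappa_\lambda(t)=\int_{|s|\ge|t|}|\varphi_\lambda(s)|\,ds$. For $t\ge0$, we have
\[
|y-\varphi_\lambda*y|\le\kappa_\lambda*|y'|+|y(0)|\,\kappa_\lambda\,.
\]
Since $\|\kappa_\lambda\|_{L^1}=O(1/\lambda)$, \eqref{mean_conv} gives $\MM[|y|]=O(1/\lambda)$. We let $\lambda\to\infty$.
\end{proof}

\subsection{Absence of resonant time frequencies}

\begin{proposition}\label{prop:band}
For every $k\neq0$, the function $y=y^{(2r-1)}_k$ has no spectrum in $(-|k|,|k|)$.
\end{proposition}

\begin{proof}
Fix $\varphi$ with $\widehat\varphi\in C_c^\infty((-|k|,|k|))$.

\medskip\noindent
\textbf{Step 1: One dyadic scale.}
Let $L\ge L_0$. Take $\eta\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. For $t_0\ge2T$, set $\eta_0(t)=\eta((t-t_0)/T)$. We multiply the first expression in \eqref{B_eq} by $\eta_0(t)\ee^{\ii\omega t}$ and integrate by parts in time. This gives
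\[
|\widehat{\eta_0y}(\omega)|\lesssim\int_{|t-t_0|\le2T}R_i\,dt\qquad(\omega\in I_i)\,.
\]
We have $|I_i|\le1/T$. Hence Plancherel's theorem, Minkowski's inequality and Proposition \ref{prop:errors} yield
\[
\|\varphi*(\eta_0y)\|_{L^2(\R)}\lesssim T^{-1/2}\int_{|t-t_0|\le2T}\Bigl(\sum_iR_i^2\Bigr)^{1/2}dt\le T^{-1/2}\int_{|t-t_0|\le2T}Q_{k,L}\,\delta_L(\Psi)\,dt\,.
\]
Let $\kappa_L(s)=|\varphi(s)|\one_{|s|\ge T/2}$, so that $\|\kappa_L\|_{L^1}\lesssim1/T=L^r2^{-L}$. For $|t-t_0|\le T/2$, we have $|\varphi*((1-\eta_0)y)|\le\kappa_L*|y|$. By the Cauchy--Schwarz inequality,
\[
\int_{|t-t_0|\le T/2}|\varphi*y|\,dt\lesssim\int_{|t-t_0|\le2T}Q_{k,L}\,\delta_L(\Psi)\,dt+\int_{|t-t_0|\le T/2}\kappa_L*|y|\,dt\,.
\]
Summing over $t_0=2T,3T,\ldots$, we obtain, for all $\tau\geq 2T$,
\begin{equation}\label{one_scale}
\int_{2T}^\tau|\varphi*y|\,dt\lesssim\int_0^{\tau+3T}\bigl(Q_{k,L}\,\delta_L(\Psi)+\kappa_L*|y|\bigr)\,dt\,.
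\end{equation}
The implied constant is independent of $L$ and $\tau$.

\medskip\noindent
\textbf{Step 2: Summation over the scales.}
We divide \eqref{one_scale} by $L\tau$, sum over $L_0\le L\le K$, and then let $\tau\to\infty$. By \eqref{mean_conv},
\[
h_K\,\MM[|\varphi*y|]\lesssim\MM\Bigl[\sum_{L=L_0}^K\frac{Q_{k,L}\,\delta_L(\Psi)}L\Bigr]+\MM[|y|]\,.
\]
The Cauchy--Schwarz inequality and \eqref{delta_sum} now give
\[
\MM[|\varphi*y|]\lesssim\frac1{h_K^{1/2}}\Bigl(\frac1{h_K}\sum_{L=L_0}^K\frac{\MM[Q_{k,L}^2]}L\Bigr)^{1/2}\MM\bigl[\|\Psi\|_*^2\bigr]^{1/2}+\frac{\MM[|y|]}{h_K}\,.
\]
Since $h_K\to\infty$, condition (c) shows that the right-hand side tends to zero along a subsequence.
\end{proof}

\subsection{Removing the Wick powers}

\begin{proposition}\label{prop:descent}
Let $1\le j\le2r$.
\begin{itemize}
\item[(i)] Suppose that $y^{(j)}_k$ has no spectrum in $(-|k|,|k|)$ for all $k\neq0$. Then $y^{(j-1)}_m$ has no spectrum in $\R$ for all $m\neq0$.
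\item[(ii)] Suppose that $y^{(j)}_k$ has no spectrum in $\R$ for all $k\neq0$. Then $y^{(j-1)}_m$ has no spectrum in $\R$ for all $m\in\Z^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Fix $m$. In case (i), take $\widehat\varphi\in C_c^\infty((-\infty,|m|/2))$. In case (ii), take $\widehat\varphi\in C_c^\infty(\R)$. We claim that
\begin{equation}\label{descent_claim}
\MM\bigl[|\varphi*y^{(j-1)}_m|\bigr]=0\,.
\end{equation}
This proves (ii). In case (i), it shows that $y^{(j-1)}_m$ and $y^{(j-1)}_{-m}$ have no spectrum in $(-\infty,|m|/2)$. By conjugation, $y^{(j-1)}_m$ has none in $(-|m|/2,\infty)$ either. These two half-lines cover $\R$, so (i) follows.

\medskip\noindent
\textbf{Step 1: Replacing $a_n$ by its free evolution.}
By \eqref{ab_eq}, for $t\ge0$ and $t-s\ge0$,
\[
\Bigl(\sum_{n\in D_L}\bigl|a_n(t-s)-\ee^{\ii\jb ns}a_n(t)\bigr|^2\Bigr)^{1/2}\lesssim N^{1/4}\Bigl|\int_{t-s}^tg_1\Bigr|\,,\qquad g_1:=\|U_p\|_{H^{-1/4}}\,.
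\]
Moreover, $(\sum_{n\in D_L}|y^{(j)}_{n+m}|^2)^{1/2}\lesssim N^{1/2}g_2$, where $g_2:=\|U_j\psi\|_{H^{-1/2}}$. Set $\varphi_n(s)=\varphi(s)\ee^{-\ii\jb ns}$. Since $\jb n/|C_{m,L}|\lesssim1/N$, we obtain for $t\ge0$
\begin{equation}\label{Y_split}
\Bigl|(\varphi*Y^{(j)}_{m,L})(t)-\frac1{|C_{m,L}|}\sum_{n\in C_{m,L}}\jb n\,\overline{a_n(t)}\,(\varphi_n*y^{(j)}_{n+m})(t)\Bigr|\lesssim N^{-1/4}G(t)\,,
\end{equation}
where
\[
G(t)=\int|\varphi(s)|\,\Bigl|\int_{t-s}^tg_1\Bigr|\,g_2(t-s)\,ds\,.
\]
The function $G$ does not depend on $L$. By Young's and H\"older's inequalities, $G\le\kappa*g_1^3+|\varphi|*g_2^{3/2}$, where $\kappa(t)=\int_{|s|\ge|t|}s^2|\varphi(s)|\,ds$. Hence $\MM[G]<\infty$ by \eqref{mean_conv}, (b) and \eqref{three_halves}.

\medskip\noindent
\textbf{Step 2: The sum in \eqref{Y_split} has mean zero.}
We have $\widehat{\varphi_n}(\omega)=\widehat\varphi(\omega-\jb n)$. For $n\in C_{m,L}$,
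\[
|n+m|\ge|n|+\frac{n\cdot m}{|n|}\ge\jb n+\frac{|m|}2-\frac1N\,.
\]
Thus, in case (i) and for large $L$, the support of $\widehat{\varphi_n}$ lies in $(0,|n+m|)$. In both cases, the hypothesis therefore gives $\MM[|\varphi_n*y^{(j)}_{n+m}|]=0$ for large $L$ and all $n\in C_{m,L}$. By Jensen's inequality, \eqref{mean_conv} and \eqref{three_halves}, the same function has a finite mean of order $3/2$. By interpolation, its mean of order $4/3$ vanishes. H\"older's inequality and (b) then give $\MM[|a_n|\,|\varphi_n*y^{(j)}_{n+m}|]=0$.

\medskip\noindent
\textbf{Step 3: Conclusion.}
Steps 1 and 2 give $\MM[|\varphi*Y^{(j)}_{m,L}|]\lesssim N^{-1/4}\MM[G]$. By Proposition \ref{prop:wide} and \eqref{mean_conv},
\[
\MM\bigl[|\varphi*y^{(j-1)}_m|\bigr]\lesssim N^{-1/4}\MM[G]+\MM[P_{j,m,L}^2]^{1/2}\,\MM[\|\Psi\|_*^2]^{1/2}\,.
\]
We let $L\to\infty$ and use (d) to obtain \eqref{descent_claim}.
\end{proof}

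\begin{proof}[Proof of Theorem \ref{thm:bound}]
We start from Proposition \ref{prop:band} and apply Proposition \ref{prop:descent} (i) for $j=2r-1,\ldots,1$. It follows that $\widehat\psi(m)=y^{(0)}_m$ has no spectrum in $\R$ for $m\neq0$.

It remains to treat the zero mode. For every $m$, we have
\begin{equation}\label{mode_eq}
\partial_t^2\widehat\psi(m)+\jb m^2\widehat\psi(m)+p\,y^{(2r)}_m=0\,.
\end{equation}
In particular, $\widehat\psi(m)$ and its first two derivatives have finite mean. For $m\neq0$, two applications of Lemma \ref{lem:derivative} show that $\partial_t^2\widehat\psi(m)$ has no spectrum in $\R$. By \eqref{mode_eq}, the same is true of $y^{(2r)}_m$. We apply Proposition \ref{prop:descent} (ii) for $j=2r,\ldots,1$, and we find that $\widehat\psi(0)$ has no spectrum in $\R$.

The theorem now follows from Lemma \ref{lem:derivative}, applied first to $\widehat\psi(m)$ and then to $\partial_t\widehat\psi(m)$.
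\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ap}]
An almost periodic solution is bounded, and its Fourier coefficients are almost periodic. A scalar almost periodic function whose modulus has mean zero vanishes identically. This proves (i).

If $\Psi$ is bounded in $\HH^s$ with $s>1/2$, then its high frequencies are uniformly small in $\HH$. Theorem \ref{thm:bound} therefore gives $\MM[\|\Psi\|_{\HH}]=0$. If $\Psi'$ is a second such solution, then the conserved quantity $|\sigma(\Psi,\Psi')|$ has mean zero, and so it vanishes. Since $\sigma((g,0),(0,g))=\|g\|_{L^2}^2$, we obtain (ii).
\end{proof}

\section{First integrals are constant. Proof of Theorem \ref{thm:integrals}}\label{sec:integrals}

We first record how the measure $\mu$ behaves along lines. In this section, $h\neq 0$ denotes a pair of real trigonometric polynomials.

\begin{lemma}\label{lem:lines}
\begin{itemize}
\item[(i)] A measurable property holds $\mu$-almost surely if and only if it holds at $z+\theta h$ for $\mu\otimes d\theta$-almost every $(z,\theta)$.
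\item[(ii)] If $G_i\to0$ in $L^1(\mu)$, then along a subsequence $G_i(z+\theta h)\to0$ in $L^1_{\mathrm{loc}}(d\theta)$ for almost every $z$.
\item[(iii)] Let $F\in\DD$. For almost every $z$, the function $\theta\mapsto F(z+\theta h)$ has weak derivative $\sigma(X_F(z+\theta h),h)$. In particular, $X_F$ is determined by $F$. If $X_F=0$, then $F$ is constant.
\end{itemize}
\end{lemma}

\begin{proof}
We disintegrate along the lines parallel to $h$. The conditional measures of $\mu_0$ are non-degenerate Gaussians. By \eqref{binomial}, on almost every line the function $\int U_{p+1}\,dx$ agrees almost everywhere with a polynomial. Hence the conditional measures of $\mu$ have positive continuous densities. This proves (i). It also proves (ii), if we choose a subsequence with $\sum_i\|G_i\|_{L^1(\mu)}<\infty$.

The formula in (iii) holds for cylindrical functions, and it passes to the limit by (ii). Using (i) for a countable dense set of directions $h$, we see that $F$ determines $X_F$. If $X_F=0$, then $F$ is almost surely independent of each real Fourier coordinate. These coordinates are independent under $\mu_0$, which is equivalent to $\mu$. Hence $F$ is constant by Kolmogorov's zero--one law.
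\end{proof}

\begin{proposition}[First integrals give solutions of the linearized equation]\label{prop:equivariant}
Let $F\in\DD$ be a first integral. Then, for every $t$,
\begin{equation}\label{equivariant}
X_F(\Phi_tz)=\Lambda_t(z)X_F(z)\qquad\text{for almost every }z\,.
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$ and $h$. For almost every $z$, consider the solution $w_\theta$ of \eqref{w_eq} with data $\theta h$. Let $O_z$ be the open set of $\theta$ for which it exists up to time $t$. By Proposition \ref{prop:flow} (i),
\[
\gamma(\theta)=S(t)z+(w_\theta(t),\partial_tw_\theta(t))
\]
is a $C^1$ curve on $O_z$, and $\gamma'$ is continuous with values in $\HH^{1-\epsilon}\subset\HH$. By Lemma \ref{lem:lines} (i), \eqref{binomial} and uniqueness, almost every $\theta$ belongs to $O_z$ and satisfies
\[
\gamma(\theta)=\Phi_t(z+\theta h)\,,\qquad\gamma'(\theta)=\Lambda_t(z+\theta h)h\,.
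\]
The second identity is obtained by differentiating \eqref{w_eq} in $\theta$.

Let $F_i$ be as in Definition \ref{def:space}. On $O_z$, we have
\begin{equation}\label{chain}
\frac d{d\theta}F_i(\gamma(\theta))=\sigma\bigl(X_{F_i}(\gamma(\theta)),\gamma'(\theta)\bigr)\,.
\end{equation}
Since $\mu$ is invariant, $F_i\circ\Phi_t\to F\circ\Phi_t=F$ in $L^2(\mu)$, and $X_{F_i}\circ\Phi_t\to X_F\circ\Phi_t$ in $L^2(\mu;\HH)$. By Lemma \ref{lem:lines} (ii), we may pass to the limit in \eqref{chain} in the sense of distributions on $O_z$. We compare the result with Lemma \ref{lem:lines} (iii), and we then use Lemma \ref{lem:lines} (i). This gives, almost surely,
\[
\sigma(X_F(\Phi_tz),\Lambda_t(z)h)=\sigma(X_F(z),h)=\sigma(\Lambda_t(z)X_F(z),\Lambda_t(z)h)\,.
\]
As $h$ runs over a countable dense set, the vectors $\Lambda_t(z)h$ are dense in $\HH$. Since $\sigma$ is non-degenerate, \eqref{equivariant} follows.
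\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:integrals}]
Set $\Psi(t)=\Lambda_t(z)X_F(z)$. By Proposition \ref{prop:equivariant} and Fubini's theorem, for almost every $z$ we have $\Psi(t)=X_F(\Phi_tz)$ for almost every $t$. Since $X_F\in L^2(\mu;\HH_*)$, Birkhoff's theorem shows that \eqref{mean_bounded} holds almost surely.

Let $G$ be the modulus of a Fourier coefficient of one of the two components of $X_F$. By Theorem \ref{thm:bound}, $\MM[G(\Phi_tz)]=0$ almost surely. By Birkhoff's theorem again, $\E G=0$. Hence $X_F=0$, and $F$ is constant by Lemma \ref{lem:lines} (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:Liouville}]
We use the stationary case of the superposition principle in $\R^{\N}$ \cite[Theorem 7.1]{AT}. It states the following. Suppose that a probability measure $\nu$ solves the stationary Liouville equation for a Borel vector field $X$ whose coordinates are $\nu$-integrable. Then there is a random curve $z(t)$, $t\in[0,1]$, which has absolutely continuous coordinates, solves $\dot z=X(z)$, and has law $\nu$ at each time.

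We apply this to $d\nu=\rho\,d\mu$ in Fourier coordinates. Since $\rho\in L^2(\mu)$, the coordinates of $X$ are $\nu$-integrable, and $\int_0^1\|U_p(z(t))\|_{H^{-\epsilon}}dt<\infty$ almost surely. By Duhamel's formula, $z(t)-S(t)z(0)$ is continuous with values in $\HH^{1-\epsilon}$. By \eqref{binomial}, its first component solves \eqref{w_eq} with zero data. Uniqueness gives $z(t)=\Phi_tz(0)$. Thus the flow preserves $\nu$ as well as $\mu$, which means that $\rho$ is a first integral. Theorem \ref{thm:integrals} gives $\rho=1$.
\end{proof}

\appendix

\section{Wiener chaos estimates}\label{app:chaos}

\subsection{Moments and decoupling}

We refer to \cite{Jan} for the standard facts used here. Let $\xi$ be an element of the homogeneous Wiener chaos of order $j$, with values in a finite-dimensional normed space. Hypercontractivity gives
\begin{equation}\label{hyper}
(\E_0\|\xi\|^q)^{1/q}\le q^{j/2}\,(\E_0\|\xi\|^2)^{1/2}\qquad(q\ge2)\,.
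\end{equation}
The vector-valued case follows from the scalar hypercontractive inequality, because the Ornstein--Uhlenbeck semigroup satisfies $\ee^{-jt}\|\xi\|=\|\mathsf P_t\xi\|\le \mathsf P_t\|\xi\|$. Since $d\mu/d\mu_0\in L^2(\mu_0)$, we deduce that
\begin{equation}\label{transfer}
\E\|\xi\|^2\lesssim\E_0\|\xi\|^2\,,
\end{equation}
with a constant which does not depend on the normed space.

The next lemma is a special case of the classical decoupling inequality \cite{Kwa}.

\begin{lemma}[Decoupling]\label{lem:decoupling}
Let $(a_n')$ be an independent copy of $(a_n)$ under $\mu_0$. For finitely many vectors $c_{n,q}$ in a complex normed space, we have
\[
\E_0\Bigl\|\sum_{n,q}c_{n,q}\wick{\overline{a_n}\,\widehat U_j(q)}\Bigr\|^2\le2^{j+1}\,\E_0\E_0'\Bigl\|\sum_{n,q}c_{n,q}\,\overline{a_n'}\,\widehat U_j(q)\Bigr\|^2\,.
\]
\end{lemma}

\begin{proof}
Let $z,z'$ be independent with law $\mu_0$. Then $z^\pm=(z\pm z')/\sqrt2$ are also independent with law $\mu_0$. Hence $\overline{a_n(z^-)}\,\widehat U_j(z^+)(q)$ is a Wick product. Its conditional expectation given $z$ is $2^{-(j+1)/2}\wick{\overline{a_n}\,\widehat U_j(q)}(z)$. We conclude by Jensen's inequality.
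\end{proof}

\subsection{Fourier coefficients of Wick powers}

Let $s_j$ be the $j$-fold convolution of $\jb\cdot^{-2}$ on $\Z^2$, with $s_0=\one_{\{0\}}$. For $j\geq 1$,
\begin{equation}\label{s_j}
\E_0|\widehat U_j(q)|^2=j!\,s_j(q)\lesssim\frac{\log^{j-1}(2+|q|)}{\jb q^2}\,.
\end{equation}
The bound follows by induction. One splits $\sum_{n}\jb n^{-2}s_j(q-n)$ into the regions $|n|\le|q|/2$, $|q-n|\le|q|/2$, and the remaining one.

The next lemma shows that a maximum over polynomially many averages costs no further logarithm.

\begin{lemma}\label{lem:averages}
Let $j\geq 1$ and $N=2^L$ with $L\geq 2$. Let $\mathscr G$ be a family of $O(N^3)$ subsets of $\{N/2\le|n|\le3N\}$, each of cardinality $\gtrsim N$. Then
\[
\E_0\max_{\Gamma\in\mathscr G}\frac1{|\Gamma|}\sum_{n\in\Gamma}|\widehat U_j(n)|^2\lesssim\frac{L^{j-1}}{N^2}\,,\qquad
\E_0\max_{\Gamma\in\mathscr G}\frac1{|\Gamma|}\sum_{n\in\Gamma}|a_n|^2\lesssim1\,.
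\]
\end{lemma}

\begin{proof}
Since $|\mathscr G|^{1/L}\lesssim1$, it suffices to bound each average in $L^q(\mu_0)$ with $q=L$. By \eqref{hyper}, the second average has norm at most $1+L|\Gamma|^{-1/2}\lesssim1$.

For the first average, the product formula for Wick powers gives
\[
\frac1{|\Gamma|}\sum_{n\in\Gamma}|\widehat U_j(n)|^2=\sum_{l=0}^jl!\binom jl^2Z_l\,,\qquad Z_l=\sum_m\gamma_l(m)\wick{|\widehat U_{j-l}(m)|^2}\,,
\]
where $\gamma_l(m)=|\Gamma|^{-1}\sum_{n\in\Gamma}s_l(n-m)$. The term $Z_j=\gamma_j(0)$ is $O(L^{j-1}/N^2)$ by \eqref{s_j}.

For $l<j$, the variable $Z_l$ belongs to the chaos of order $2(j-l)$. We bound its norm by the norm of its unsymmetrized kernel, which gives
\[
\E_0|Z_l|^2\lesssim\sum_m\gamma_l(m)^2s_{j-l}(m)^2\,.
\]
For $|m|\le N/4$, we use that $s_{j-l}\in\ell^2$ and that $\gamma_l(m)\lesssim L^{l-1}/N^2$. When $l=0$, we even have $\gamma_0(m)=0$ there. For $|m|>N/4$, we use $s_{j-l}(m)\lesssim L^{j}/N^2$ and Young's inequality
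\[
\|\gamma_l\|_{\ell^2}\le|\Gamma|^{-1/4}\|s_l\|_{\ell^{4/3}}\lesssim N^{-1/4}\,.
\]
Together with \eqref{hyper}, these bounds give
\[
\|Z_l\|_{L^q(\mu_0)}\lesssim L^{j-l}\,\frac{L^{l-1}+L^{j}N^{-1/4}}{N^2}\lesssim\frac{L^{j-1}}{N^2}\,.\qedhere
\]
\end{proof}

\section{Proof of Propositions \ref{prop:errors} and \ref{prop:wide}}\label{app:estimates}

\subsection{The random matrix estimate}

Fix $k\neq 0$ and $L\geq L_0(k)$. Let $M^{(\ell)}$ be the matrix \eqref{M_def} with its columns restricted to $m\in D_\ell$. We write $\|\cdot\|$ for the operator norm and $\|\cdot\|_{\mathrm{HS}}$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:matrix}
For all $\ell\ge0$, we have
\[
2^{-\ell}\,\E\|M^{(\ell)}\|^2\lesssim L^r\,2^{-|\ell-L|/2}+L^{-1}\one_{\ell<L}\,.
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: Decoupling.}
Let $c_n=\jb n/J\lesssim L^{-r}$, and let $K_{nm}=\widehat U_{2r}(n+k-m)$ for $n\in D_L$ and $m\in D_\ell$. By \eqref{transfer} and Lemma \ref{lem:decoupling}, it suffices to bound $\E_0\E_0'\|M'\|^2$, where
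\[
M'_{im}=\sum_{n\in\Gamma_i}c_n\,\overline{a_n'}\,K_{nm}\,.
\]
The Gram matrix $\mathsf G=M'(M')^*$ has entries
\[
\mathsf G_{ii'}=\sum_{n\in\Gamma_i}\sum_{n'\in\Gamma_{i'}}c_nc_{n'}\,\overline{a_n'}\,a_{n'}'\,(KK^*)_{nn'}\,.
\]
The sets $\Gamma_i$ are disjoint, so $\E_0'\mathsf G$ is diagonal. The variables $\overline{a_n'}a_{n'}'-\one_{n=n'}$ are orthonormal, so
\[
\E_0'\|\mathsf G-\E_0'\mathsf G\|_{\mathrm{HS}}^2\lesssim L^{-4r}\|KK^*\|_{\mathrm{HS}}^2\,.
\]
Since $\|M'\|^2=\|\mathsf G\|$, we obtain
\begin{equation}\label{gram}
\E_0'\|M'\|^2\lesssim L^{-2r}\Bigl(\max_i\sum_{n\in\Gamma_i}\sum_{m\in D_\ell}|K_{nm}|^2+\|KK^*\|_{\mathrm{HS}}\Bigr)\,.
\end{equation}

\medskip\noindent
\textbf{Step 2: The Hilbert--Schmidt norm.}
Let $\mathcal A$ be a finite set which contains all the frequencies $n+k-m$ occurring in $K$. Let $\widetilde U$ be the Fourier projection of $U_{2r}$ onto $\mathcal A$. Then $K=\Pi'\widetilde U\Pi$, where $\Pi$ and $\Pi'$ are the Fourier projections onto $D_\ell$ and $D_L+k$. Hence
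\[
0\le K^*K\le\Pi|\widetilde U|^2\Pi\,,\qquad0\le KK^*\le\Pi'|\widetilde U|^2\Pi'\,.
\]
The Hilbert--Schmidt norm is monotone on nonnegative operators, and it takes the same value on $K^*K$ and $KK^*$. In the Fourier basis, each column of the operator $|\widetilde U|^2$ has norm $\|\widetilde U\|_{L^4}^2$. Therefore
\begin{equation}\label{HS}
\|KK^*\|_{\mathrm{HS}}\lesssim2^{\min(\ell,L)}\|\widetilde U\|_{L^4}^2\,,\qquad\E_0\|\widetilde U\|_{L^4}^2\lesssim\sum_{q\in\mathcal A}s_{2r}(q)\,.
\end{equation}
The second bound follows from \eqref{hyper}, applied at each point of $\T^2$.

\medskip\noindent
\textbf{Step 3: The case $\ell\ge L-2$.}
We take for $\mathcal A$ a ball of radius comparable to $2^\ell$. By \eqref{s_j}, $\E_0\|\widetilde U\|_{L^4}^2\lesssim\ell^{2r}$. The maximum in \eqref{gram} is at most $J\|\widetilde U\|_{L^2}^2$. Hence
\[
2^{-\ell}\,\E_0\E_0'\|M'\|^2\lesssim2^{-\ell}L^{-2r}(J+N)\,\ell^{2r}\lesssim L^r\,2^{L-\ell}(\ell/L)^{2r}\lesssim L^r\,2^{-|\ell-L|/2}\,.
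\]

\medskip\noindent
\textbf{Step 4: The case $\ell\le L-3$.}
Now $|m|,|k|\le N/4$, so we may take $\mathcal A=\{N/2\le|q|\le3N\}$. By \eqref{s_j}, $\E_0\|\widetilde U\|_{L^4}^2\lesssim L^{2r-1}$. We apply Lemma \ref{lem:averages} to the sets $\Gamma_i+k-m$ with $m\in D_\ell$. It shows that the maximum in \eqref{gram} has expectation $\lesssim4^\ell JL^{2r-1}/N^2$. Together with \eqref{HS}, this gives
\[
2^{-\ell}\,\E_0\E_0'\|M'\|^2\lesssim L^{-2r}\Bigl(\frac{2^\ell JL^{2r-1}}{N^2}+L^{2r-1}\Bigr)\lesssim L^{r-1}2^{\ell-L}+L^{-1}\,.\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:errors}}

Write $R_i=R_i'+R_i''$ for the two terms in \eqref{R_def}, and set
\[
A=\max_i\frac1J\sum_{n\in\Gamma_i}|a_n|^2+T^2\max_i\frac1J\sum_{n\in\Gamma_i}|\widehat U_p(n)|^2\,.
\]
Each maximum is the squared norm of a vector-valued homogeneous chaos. By \eqref{transfer} and Lemma \ref{lem:averages},
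\[
\E A\lesssim1+T^2L^{2r}/N^2\lesssim1\,.
\]
The sets $\Gamma_i+k$ are disjoint, and they lie in $D_{L-1}\cup D_L\cup D_{L+1}$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:sectors},
\[
\sum_i(R_i')^2\lesssim\frac{N^2A}{JT^2}\sum_i\sum_{n\in\Gamma_i}|b_{n+k}|^2\lesssim A\,\frac NT\sum_{|\ell-L|\le1}\varepsilon_\ell(\Psi)^2\lesssim A\,\delta_L(\Psi)^2\,.
\]

For the second term, we use $\|\widehat\psi\|_{\ell^2(D_\ell)}\le2^{-\ell/2}\varepsilon_\ell(\Psi)$ and the Cauchy--Schwarz inequality to get
\[
\Bigl(\sum_i(R_i'')^2\Bigr)^{1/2}\le\sum_\ell2^{-\ell/2}\|M^{(\ell)}\|\,\varepsilon_\ell(\Psi)\le(A')^{1/2}\delta_L(\Psi)\,,\qquad A'=\sum_\ell\frac{2^{-\ell}\|M^{(\ell)}\|^2}{\alpha_{L,\ell}}\,.
\]
By Lemma \ref{lem:matrix} and \eqref{delta_def},
\[
\E A'\lesssim\sum_\ell2^{-|\ell-L|/4}+\sum_{\ell<L}\frac1{\sqrt{L(\ell+1)}}\lesssim1\,.
\]
The proposition follows with $Q_{k,L}=C(A+A')^{1/2}$. \qed

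\subsection{Proof of Proposition \ref{prop:wide}}

By \eqref{contraction}, the difference to be estimated equals $\sum_q\xi_q\widehat\psi(q)$, where
\[
\xi_q=\frac1{|C_{m,L}|}\sum_{n\in C_{m,L}}\jb n\wick{\overline{a_n}\,\widehat U_j(n+m-q)}\,.
\]
We may therefore take $P_{j,m,L}^2=\sum_q\jb q^{-1}|\xi_q|^2$. By \eqref{transfer} and Lemma \ref{lem:decoupling},
\[
\E P_{j,m,L}^2\lesssim N^{-2}\sum_{n\in C_{m,L}}\sum_q\jb q^{-1}s_j(n+m-q)\,.
\]
By \eqref{s_j}, we have $s_j\lesssim\jb\cdot^{-3/2}$. Hence the inner sum is $\lesssim\jb{n+m}^{-1/2}\lesssim N^{-1/2}$. Since $|C_{m,L}|\lesssim N^2$, the claim follows. \qed

\end{document}
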